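# Infinite compact groups with the automatic continuity property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that every homomorphism from the compact group $\prod_{n\ge5}\mathrm{Alt}(n)$ to a separable topological group is continuous. This answers the question whether a non-discrete locally compact Polish group can have the automatic continuity property. More generally, a product of nontrivial $d$-generated finite groups has this property if and only if the least degree of a nontrivial linear representation of the factors, over all fields, tends to infinity.

## 1. Introduction

A Polish group has the *automatic continuity property* if every homomorphism from it to a Polish group is continuous. Many large groups have this property, including $\mathrm{Sym}(\mathbb N)$, the homeomorphism groups of compact manifolds and the unitary group of $\ell^2$; see [KR], [RS] and the survey [RSu]. None of these is locally compact. The following question is stated by Le Maître and Wesolek [LW].

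> Is there a non-discrete locally compact Polish group which has the automatic continuity property?

We show that there is.

### Previous results

A non-open subgroup of countable index gives a discontinuous action on a countable set. Hernández, Hofmann and Morris [HHM] used such subgroups as a source of nonmeasurable subgroups. They obtained them from ultrafilters and from the theorem of Thomas [Th] and Kallman [Ka] that matrix groups act faithfully on countable sets. Their argument shows that a compact group with automatic continuity must be profinite and *strongly complete*, meaning that all its subgroups of finite index are open. Thomas and Zapletal [TZ] studied the role of ultrafilters in the failure of automatic continuity for products of finite groups.

The best previous positive results for compact groups restrict the target.

* **Finite and profinite targets.** Saxl and Wilson [SW] determined the strongly complete products of finite simple groups. Nikolov and Segal [NS1] proved that all finitely generated profinite groups are strongly complete.
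* **The target $\mathrm{Sym}(\mathbb N)$.** Thomas [Th] determined the products of finite simple groups in which every subgroup of index less than $\mathfrak c=2^{\aleph_0}$ is open.
* **Polish targets that are locally compact or have a compatible bi-invariant metric.** Le Maître and Wesolek [LW] proved continuity for a class of profinite branch groups.

### New results

Call a subset $W$ of a group *large* if $W=W^{-1}$ and fewer than $\mathfrak c$ left translates of $W$ cover the group. No measurability is assumed. We write $W^k$ for the set of products of $k$ elements of $W$.

**Theorem A.** *Let $G=\prod_{n\ge5}\mathrm{Alt}(n)$. For every large $W\subseteq G$, the set $W^{40}$ contains an open subgroup. Every homomorphism from $G$ to a topological group of density less than $\mathfrak c$, in particular to a separable one, is continuous.*

The proof is elementary and self-contained. It shows in particular that $G$ has the Steinhaus property of Rosendal and Solecki [RS].

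Our second result is a classification. Define the *rank* $\operatorname{rk}S$ of a finite simple group $S$ to be the largest $n$ such that $S$ is isomorphic to $\mathrm{Alt}(n)$ or to a nonabelian simple classical group with natural module of dimension $n$. Cyclic groups, and simple groups with no such description, are given rank $0$. For a nontrivial finite group $P$, let

* $\rho(P)$ be the least rank of a simple quotient of $P$;
* $\delta(P)$ be the least $r$ for which there is a nontrivial homomorphism $P\to \mathrm{GL}_r(K)$ for some field $K$.

**Theorem B.** *Let $(G_n)_{n\in\mathbb N}$ be nontrivial finite groups, each generated by $d$ elements, and let $G=\prod_nG_n$. The following are equivalent.*

* (a) *$\rho(G_n)\to\infty$.*
* (b) *There is $k$ such that $W^k$ contains an open subgroup for every large $W\subseteq G$.*
* (c) *Every homomorphism from $G$ to a topological group of density less than $\mathfrak c$ is continuous.*
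* (d) *$G$ has the automatic continuity property.*
* (e) *Every subgroup of countable index in $G$ is open.*
* (f) *$\delta(G_n)\to\infty$.*

*The exponent in* (b) *can be chosen to depend only on $d$.*

For simple factors, the equivalence of (a) and (e) goes back to [Th]. The implication from (a) to (b), (c) and (d) is new already in that case. Theorem B uses the classification of finite simple groups. The bound on the number of generators cannot be omitted (Section 7).

**Corollary C.**

1. *A product $\prod_nS_n$ of finite simple groups has the automatic continuity property if and only if $\operatorname{rk}S_n\to\infty$.*
2. *If the conditions of Theorem B hold, the product topology is the only Hausdorff group topology on $G$ of density less than $\mathfrak c$.*
3. *Every second countable profinite group is a closed subgroup of a compact Polish group with the automatic continuity property.*
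4. *There is a non-discrete, topologically simple, locally compact Polish group with the automatic continuity property.*

### Method

We test a compact group against partitions into few pieces. The two sources of coset partitions in [HHM], ultrafilters and matrix groups, give the necessity of (f). For sufficiency we work with arbitrary partitions, and show that the obstruction just described is the only one.

The pieces need not be measurable, so we replace the Steinhaus–Weil theorem by two commutator arguments. The first controls finitely supported elements. It is a variant of the diagonal arguments of [DNT] and [RS]. The second controls the quotient by the finitely supported elements. It uses a configuration due to McKenzie [Mc] and Churkin [Ch], which Monod [Mo] showed to obstruct embeddings in separable groups. For Theorem B we must carry this configuration through Frattini extensions, where it need not lift. We do so by using two different primes.

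Our conventions are $[x,y]=x^{-1}y^{-1}xy$ and $x^t=t^{-1}xt$.

## 2. Colourings

A *colouring* of a group $\Gamma$ is a map $\chi$ from $\Gamma$ to a set of cardinality less than $\mathfrak c$. A finite tuple of colourings is again a colouring. Put
$$D(\chi)=\{x^{-1}y:\ \chi(x)=\chi(y)\}.$$
This set is large and contains $1$. Conversely, if $W$ is large, fix a cover by fewer than $\mathfrak c$ translates and colour each element by a translate containing it. Then
$$D(\chi)\subseteq W^2.\tag{1}$$

**Lemma 2.1.** *For any topological group $G$, condition* (b) *of Theorem B implies condition* (c).

*Proof.* Let $\varphi:G\to H$ be a homomorphism, and let $Q\subseteq H$ be dense with $|Q|<\mathfrak c$. Given an identity neighbourhood $U$ in $H$, choose a symmetric open identity neighbourhood $V$ with $V^{2k}\subseteq U$. Since $H=QV$, we can choose $\chi(g)\in Q$ with $\varphi(g)\in\chi(g)V$ for each $g\in G$. Then $\varphi(D(\chi))\subseteq V^2$. So $\varphi^{-1}(U)$ contains $D(\chi)^k$, and hence an open subgroup. ∎

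For $x\in\Gamma$, let $\|x\|_\Gamma$ be the least $k\geq 0$ such that $x\in D(\chi)^k$ for **every** colouring $\chi$ of $\Gamma$. If there is no such $k$, put $\|x\|_\Gamma=\infty$.

We will use the following immediate observation. If $\pi:\Gamma\to\Lambda$ is a homomorphism, $\sigma:\Lambda\to\Gamma$ is a set-theoretic section of $\pi$, and $\chi$ is a colouring of $\Gamma$, then
$$D(\chi\circ\sigma)\subseteq\pi(D(\chi)).\tag{2}$$

**Lemma 2.2.**

1. *$\|x^{-1}\|=\|x\|$ and $\|xy\|\le\|x\|+\|y\|$.*
2. *If $\theta:\Gamma\to\Lambda$ is a homomorphism, then $\|\theta(x)\|_\Lambda\le\|x\|_\Gamma$. In particular $\|\cdot\|$ is invariant under conjugation.*
3. *Let $A,B$ be normal subgroups of $\Gamma$ with $[A,B]=1$. If $\|xA\|_{\Gamma/A}\le k$ and $\|yB\|_{\Gamma/B}\le k$, then $\|[x,y]\|_\Gamma\le4k$.*

*Proof.* Part 1 is clear. Part 2 follows from $\theta(D(\chi\circ\theta))\subseteq D(\chi)$.

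For part 3, let $\chi$ be a colouring of $\Gamma$. Put $t=y^x$ and
$$\chi'(g)=(\chi(g),\chi(gx),\chi(gt)).$$
If $u\in D(\chi')$, then $u,u^x,u^t\in D(\chi)$. By (2), there are $v,w\in D(\chi')^k$ with $xv^{-1}\in A$ and $yw^{-1}\in B$. Hence
$$1=[xv^{-1},yw^{-1}]=v\cdot w^x\cdot(v^{-1})^t\cdot[x,y]\cdot w^{-1}.$$
Therefore $[x,y]=v^t\,(w^x)^{-1}\,v^{-1}\,w\in D(\chi)^{4k}$. ∎

## 3. A criterion for products

In this section $G=\prod_nG_n$ is a product of finite groups. Let $F=\bigoplus_nG_n$ be the subgroup of finitely supported elements. We call $G/F$ the *reduced product*. Let $G_{\ge N}$ be the open subgroup of elements whose coordinates below $N$ are trivial, and put $F_{\ge N}=F\cap G_{\ge N}$.

**Lemma 3.1.** *For every colouring $\chi$ of $G$ there is $N$ such that $[a,b]\in D(\chi)^4$ for all $a,b\in F_{\ge N}$.*

*Proof.* Write $D=D(\chi)$ and suppose the conclusion fails. Let $T$ be the countable set of finite binary strings. We can choose pairwise disjoint finite sets $I_s\subseteq\mathbb N$ for $s\in T$, and elements $a_s,b_s$ supported in $I_s$, such that
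$$[a_s,b_s]\notin D^4.$$
For $X\subseteq T$ put $a_X=\prod_{s\in X}a_s$ and $b_X=\prod_{s\in X}b_s$. These products make sense because the supports are disjoint. Put $\kappa(X)=(\chi(a_X),\chi(b_X))$.

For $\alpha\in2^{\mathbb N}$, let $T_\alpha$ be the set of finite initial segments of $\alpha$. Call $s\in T_\alpha$ *$\alpha$-good* if there are $X,X'\subseteq T_\alpha$ such that $\kappa(X)=\kappa(X')$ and $s$ is the shortest element of $X\triangle X'$.

Every infinite subset of $T_\alpha$ contains an $\alpha$-good string, since two of its $\mathfrak c$ subsets have the same value of $\kappa$. So only finitely many strings of $T_\alpha$ fail to be $\alpha$-good. Choose $M(\alpha)$ such that all strings in $T_\alpha$ of length at least $M(\alpha)$ are $\alpha$-good.

Infinitely many $\alpha$ have the same value $M(\alpha)=M$. Two of them, $\alpha\ne\beta$, agree in their first $M$ digits. Their longest common initial segment $s$ is then both $\alpha$-good and $\beta$-good. Take witnesses $X,X'\subseteq T_\alpha$ and $Y,Y'\subseteq T_\beta$, named so that $s\in X'\setminus X$ and $s\in Y'\setminus Y$. Then
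$$x=a_X^{-1}a_{X'}=a_sx',\qquad y=b_Y^{-1}b_{Y'}=b_sy'$$
both lie in $D$. Here $x'$ is supported in the sets $I_t$ with $t\in T_\alpha$ longer than $s$, and $y'$ is supported in the sets $I_t$ with $t\in T_\beta$ longer than $s$.

Thus $I_s$ and the supports of $x'$ and $y'$ are pairwise disjoint. It follows that $[a_s,b_s]=[x,y]\in D^4$, a contradiction. ∎

Call an element $c$ of a group $P$ *$m$-special* if there are $a_1,b_1,\dots,a_m,b_m\in P$ such that $[a_i,b_i]=c$ for all $i$, and $\langle a_i,b_i\rangle$ commutes elementwise with $\langle a_j,b_j\rangle$ for $i\ne j$. Conjugates, inverses and homomorphic images of $m$-special elements are $m$-special.

**Lemma 3.2.** *Let $c=(c_n)\in G$. Suppose that $c_n$ is $m_n$-special in $G_n$ for all sufficiently large $n$, where $m_n\to\infty$. Then $\|cF\|_{G/F}\le4$.*

*Proof.* We may ignore finitely many coordinates. Put $l_n=\lfloor\log_2m_n\rfloor$. Choose $2^{l_n}$ of the pairs witnessing that $c_n$ is $m_n$-special, and index them as $(a_{n,s},b_{n,s})$ by the binary strings $s$ of length $l_n$. For $\alpha\in2^{\mathbb N}$ define elements of $G/F$ by
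$$a_\alpha=(a_{n,\alpha|l_n})_nF,\qquad b_\alpha=(b_{n,\alpha|l_n})_nF.$$
Then $[a_\alpha,b_\alpha]=cF$. If $\alpha\ne\beta$, then $\alpha|l_n\ne\beta|l_n$ for all large $n$, so $\langle a_\alpha,b_\alpha\rangle$ commutes with $\langle a_\beta,b_\beta\rangle$.

We finish with Churkin's argument, as presented in [Mo]. Let $\chi$ be a colouring of $G/F$. There are distinct $\alpha,\beta,\gamma$ on which the map $\xi\mapsto(\chi(a_\xi),\chi(b_\xi))$ takes the same value. Then $a_\beta^{-1}a_\alpha$ and $b_\gamma^{-1}b_\alpha$ lie in $D(\chi)$. The commutation relations give
$$cF=[a_\alpha,b_\alpha]=[a_\beta^{-1}a_\alpha,\ b_\gamma^{-1}b_\alpha]\in D(\chi)^4.\qquad∎$$

**Proposition 3.3.** *Suppose that*

* *for all sufficiently large $n$, every element of $G_n$ is a product of $w$ commutators, and*
* *$\|x\|_{G/F}\le k$ for all $x\in G/F$.*

*Then $W^{2k+8w}$ contains an open subgroup for every large $W\subseteq G$.*

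*Proof.* Choose $\chi$ as in (1) and put $D=D(\chi)$. By Lemma 3.1 and the first hypothesis, $F_{\ge N}\subseteq D^{4w}$ for some $N$.

The map $G_{\ge N}\to G/F$ is onto, with kernel $F_{\ge N}$. Apply (2) to this map and to the restriction of $\chi$ to $G_{\ge N}$. The second hypothesis gives
$$G_{\ge N}=(D\cap G_{\ge N})^k\,F_{\ge N}\subseteq D^{k+4w}\subseteq W^{2k+8w}.\qquad∎$$

## 4. Proof of Theorem A

For a prime $p$ and $m\ge1$, let $E(p,m)$ be the Heisenberg group $\mathbb F_p^m\times\mathbb F_p^m\times\mathbb F_p$, with multiplication
$$(u,v,t)(u',v',t')=(u+u',\ v+v',\ t+t'+u\cdot v').$$
Its central element $z=(0,0,1)$ has order $p$. It is $m$-special, as witnessed by $a_i=(e_i,0,0)$ and $b_i=(0,e_i,0)$.

The regular action of $E(p,m)$ is by even permutations. For odd $p$ this is clear. For $p=2$ the group is not cyclic, so each element has an even number of cycles, all of the same length.

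In the regular action $z$ has $p^{2m}$ cycles of length $p$. Taking several regular orbits together with fixed points, we obtain the following.

$(*)$ *A product of disjoint transpositions whose number is divisible by $4^m$ is $m$-special in $\mathrm{Alt}(n)$.*

**Lemma 4.1.** *If $m\geq1$ and $n\ge4^{m+1}$, then every $g\in\mathrm{Alt}(n)$ is a commutator in $\mathrm{Alt}(n)$, and is a product of four $m$-special elements.*

*Proof.* The cycle $x\mapsto x+1$ on $\mathbb Z/\ell$ is obtained by applying $r_j$ and then $r_{j+1}$, where $r_j(x)=j-x$ and $j$ is arbitrary. If $\ell$ is odd, each $r_j$ consists of $(\ell-1)/2$ transpositions. If $\ell$ is even, $r_j$ consists of $\ell/2-1$ transpositions for even $j$, and of $\ell/2$ for odd $j$.

The permutation $g$ has an even number of cycles of even length. Use $j=0$ on half of these and $j=1$ on the other half. This gives $g=\sigma\tau$, where $\sigma$ and $\tau$ are each a product of the same number $t$ of disjoint transpositions.

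The elements $\sigma,\tau$ are conjugate in $\mathrm{Sym}(n)$, and $\sigma$ commutes with a transposition. Hence $\tau=\sigma^h$ for some $h\in \mathrm{Alt}(n)$, and $g=[\sigma,h]$. This proves the first assertion if $t$ is even. If $t$ is odd, $\sigma$ is not in $\mathrm{Alt}(n)$, and we use the classical elementary theorem that every element of $\mathrm{Alt}(n)$, $n\ge5$, is a commutator in $\mathrm{Alt}(n)$ [Or].

For the second assertion, put $M=4^m$ and let $u\in\{0,\dots,M-1\}$ be the residue of $t$ modulo $M$. Write $\sigma=\sigma_1\sigma_0$ and $\tau=\tau_0\tau_1$, where $\sigma_0$ and $\tau_0$ consist of $u$ of the transpositions of $\sigma$ and $\tau$ respectively.

Since $4u+2(M-u)\le4M\le n$, there is a product $\pi$ of $M-u$ disjoint transpositions whose support misses the supports of $\sigma_0$ and $\tau_0$. Then
$$g=\sigma_1\cdot(\sigma_0\pi)\cdot(\pi\tau_0)\cdot\tau_1,$$
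and all four factors are $m$-special by $(*)$. ∎

For $n\ge16$, apply Lemma 4.1 with the largest admissible $m=m_n$. Then $m_n\to\infty$. By Lemmas 3.2 and 2.2, every element $x$ of the reduced product of the groups $\mathrm{Alt}(n)$ satisfies $\|x\|\le16$. Proposition 3.3, with $k=16$ and $w=1$, gives the exponent $40$. Lemma 2.1 completes the proof of Theorem A. ∎

## 5. Theorem B: (a) implies (b)

### 5.1. Results quoted from finite group theory

**Liebeck–Shalev** [LS, Theorem 1.1]. There is an absolute constant $c_0$ with the following property. If $Y$ is a nontrivial conjugacy class of a nonabelian finite simple group $S$, then $Y^j=S$ for all integers $j\ge c_0\log|S|/\log|Y|$.

**Nikolov–Segal** [NS2, Theorems 1.1 and 1.2]. Let $P$ be a finite $d$-generated group, and let $P_0$ be the intersection of the normal subgroups of $P$ with almost simple quotient.

1. If $P=P_0\langle y_1,\dots,y_r\rangle=P'\langle y_1,\dots,y_r\rangle$, then $P$ is generated by a set of conjugates of the $y_i$ whose size is bounded in terms of $r$ and $d$.
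2. If $\{y_1,\dots,y_r\}$ is a symmetric generating set of $P$, then $P'=\big(\prod_{i=1}^r\{[x,y_i]:x\in P\}\big)^f$, with $f$ bounded in terms of $r$ and $d$.

Let $J(P)$ denote the intersection of the maximal normal subgroups of $P$. Outer automorphism groups of finite simple groups are soluble. So if $P$ is perfect, its almost simple quotients are simple, and $P_0=J(P)$. Applying the two statements in succession gives the form we need.

**Lemma 5.1.** *There is $e=e(d)$ with the following property. Let $P$ be a finite perfect $d$-generated group, and let $y_1,\dots,y_d$ generate $P$ modulo $J(P)$. Then every element of $P$ is a product of $e$ commutators $[x,y]$, where $x\in P$ and $y$ is conjugate to some $y_i^{\pm1}$. In particular, every element is a product of $2e$ conjugates of the elements $y_i^{\pm1}$.* ∎

### 5.2. Simple groups of large rank

**Lemma 5.2.** *There are an absolute integer constant $C$ and a function $R$ with the following property. If $p\in\{2,3\}$, $m\ge1$, and $S$ is a finite simple group with $\operatorname{rk}S\ge R(m)$, then every element of $S$ has the form $\theta_1(z)\cdots\theta_C(z)$ for some homomorphisms $\theta_i:E(p,m)\to S$.*

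*Proof.* Put $E=E(p,m)$. By Liebeck–Shalev, it suffices to find one homomorphism $\theta:E\to S$ such that $\theta(z)$ has at least $|S|^{1/9}$ conjugates.

Let $E$ act on $\ell$ points with $\lfloor\ell/|E|\rfloor$ regular orbits and $f<|E|$ fixed points. This defines a homomorphism $E\to\mathrm{Alt}(\ell)$. The image $z_\ell$ of $z$ has $f$ fixed points and $t\le\ell/2$ cycles of length $p$.

*Alternating groups.* Let $S=\mathrm{Alt}(\ell)$. The centralizer of $z_\ell$ in $\mathrm{Sym}(\ell)$ has order $p^t\,t!\,f!$. Its logarithm is at most $\frac12\ell\log\ell+O_m(\ell)$, whereas $\log|S|=\ell\log\ell+O(\ell)$. This gives the required bound for large $\ell$.

*Classical groups.* Let the natural module of $S$ have large dimension $n$ over the field $K$, and put $q=|K|$. In the unitary case, $K$ is the quadratic extension field. Put $\ell=\lfloor n/2\rfloor-1$.

The group $\mathrm{SL}_\ell(K)$ embeds in $S$. In the linear case, use a diagonal block. In the other cases the Witt index is at least $\ell$. Let $\mathrm{SL}_\ell(K)$ act naturally on a totally singular $\ell$-space, by the dual action on a paired totally singular space, and trivially on the orthogonal complement of their sum. (In the unitary case use the conjugate-dual action.) Being perfect, this group lies in the derived subgroup of the isometry group. In every case it fixes a nonzero vector, so it meets the scalars trivially.

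Now regard $\mathrm{Alt}(\ell)$ as a group of permutation matrices in $\mathrm{SL}_\ell(K)$. The matrices commuting with $z_\ell$ form a vector space whose dimension is the number of orbits of $\langle z_\ell\rangle$ on ordered pairs. This number is
$$f^2+(\ell^2-f^2)/p\le \ell^2/2+f^2.$$
Since $|\mathrm{SL}_\ell(K)|\ge q^{\ell^2-2}$, the element $z_\ell$ has at least $q^{\ell^2/2-f^2-2}$ conjugates in $S$. When $n$ is large in terms of $m$, this exponent is at least $n^2/9$. Finally, $|S|\le q^{n^2}$. ∎

### 5.3. The general case

Assume (a). We verify the hypotheses of Proposition 3.3. They are unaffected by discarding finitely many factors. So we may assume that every $G_n$ is perfect and that $\rho(G_n)\ge R(m_n)$, where $1\le m_n\to\infty$. By Lemma 5.1, the first hypothesis holds with $w=e$.

The group $Q_n=G_n/J(G_n)$ is a direct product of nonabelian simple groups of rank at least $R(m_n)$. Applying Lemma 5.2 in each factor gives the following.

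$(**)$ *For each $p\in\{2,3\}$, every element of $Q_n$ has the form $\theta_1(z)\cdots\theta_C(z)$ with homomorphisms $\theta_i:E(p,m_n)\to Q_n$.*

**Step 1: a minimal supplement.** Choose $L_n\le G_n$ minimal subject to mapping onto $Q_n$. By minimality, any subset of $L_n$ whose image generates $Q_n$ generates $L_n$. In particular, $L_n$ is perfect and $d$-generated.

The kernel of $L_n\to Q_n$ lies in every maximal subgroup of $L_n$, since a maximal subgroup not containing it would map onto $Q_n$. So the kernel lies in the Frattini subgroup and is nilpotent. Write it as $A_n\times B_n$, where $A_n$ is a $2$-group and $B_n$ has odd order. Both are normal in $L_n$.

**Step 2: every element of $L_n/A_n$, and every element of $L_n/B_n$, is a product of $2eC$ elements that are $m_n$-special.**

Let $(P,p)$ be either $(L_n/A_n,2)$ or $(L_n/B_n,3)$. In both cases the kernel of $P\to Q_n$ has order prime to $p$. Hence every homomorphism $\theta:E(p,m_n)\to Q_n$ lifts to $P$: a Sylow $p$-subgroup of the preimage of $\operatorname{im}\theta$ maps isomorphically onto $\operatorname{im}\theta$.

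By $(**)$, we can therefore lift $d$ generators of $Q_n$ to elements $y_1,\dots,y_d\in P$, each a product of $C$ elements that are $m_n$-special in $P$. By Step 1 the $y_i$ generate $P$. Lemma 5.1 now proves the claim.

**Step 3: the reduced product of the supplements.** Let $\Lambda=\prod L_n/\bigoplus L_n$, and let $A,B$ be the images in $\Lambda$ of $\prod A_n$ and $\prod B_n$. They are commuting normal subgroups.

The quotients $\Lambda/A$ and $\Lambda/B$ are the reduced products of the groups $L_n/A_n$ and $L_n/B_n$ respectively. By Step 2 and Lemma 3.2, the function $\|\cdot\|$ is at most $8eC$ on each of them.

By Lemma 2.2(3), $\|[x,y]\|_\Lambda\le32eC$ for all $x,y\in\Lambda$. By Lemma 5.1 applied to the $L_n$, every element of $\Lambda$ is a product of $e$ commutators. Thus
$$\|x\|_\Lambda\le32e^2C\qquad(x\in\Lambda).$$

**Step 4: conclusion.** Apply Lemma 5.1 to $G_n$, taking for the $y_i$ generators of $L_n$. Every element of $G_n$ is then a product of $2e$ conjugates of elements of $L_n$. So every element of $G/F$ is a product of $2e$ conjugates of elements in the image of $\Lambda$. By Lemma 2.2,
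$$\|x\|_{G/F}\le64e^3C\qquad(x\in G/F).$$
Proposition 3.3 gives (b) with exponent $128e^3C+8e$, which depends only on $d$. ∎

## 6. Theorem B: the remaining implications

**(b) ⇒ (c)** is Lemma 2.1, and **(c) ⇒ (d)** is immediate.

**(d) ⇒ (e).** If $H$ has countable index, the coset action is a homomorphism into the Polish group $\mathrm{Sym}(G/H)$. It is continuous, so the point stabilizer $H$ is open.

**(e) ⇒ (f).** This is the construction of countable index subgroups used in [HHM, Theorem 2.3], applied to an ultraproduct as in [Th]. We use the Thomas–Kallman theorem [Th, §2], [Ka]: *if $K$ is a field with $|K|\le\mathfrak c$, then $\mathrm{GL}_r(K)$ embeds as an abstract group in $\mathrm{Sym}(\mathbb N)$.*

Suppose (f) fails. Then there are $r$, an infinite set $I\subseteq\mathbb N$, and nontrivial homomorphisms $G_n\to\mathrm{GL}_r(K_n)$ for $n\in I$. As $G_n$ is finite, we may take $K_n$ countable.

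Let $K$ be the ultraproduct of the $K_n$ along a nonprincipal ultrafilter on $I$. Then $|K|\le\mathfrak c$. The induced homomorphism $G\to\mathrm{GL}_r(K)$ is nontrivial, and it is trivial on $F$.

Hence $G$ has a nontrivial action on $\mathbb N$ in which $F$ acts trivially. Some point stabilizer is a proper subgroup of countable index. It contains the dense subgroup $F$, so it is not closed and therefore not open. Thus (e) fails.

**(f) ⇒ (a).** By the classification, a finite simple group has a nontrivial representation whose degree is bounded in terms of its rank:

* a cyclic group has one of degree $1$;
* $\mathrm{Alt}(n)$ has one of degree $n$;
* a classical group with natural module $V$ acts by conjugation on $\mathrm{End}(V)$;
* an exceptional group of Lie type has one of degree at most $248$;
* only finitely many other simple groups remain.

So if $\rho(G_n)$ is bounded along a subsequence, then so is $\delta(G_n)$. This completes the proof of Theorem B. ∎

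## 7. Consequences and sharpness

*Proof of Corollary C.*

1. Finite simple groups are $2$-generated, so Theorem B applies.

2. By (c), the identity map from the product topology to any such topology is continuous. A continuous bijection from a compact space to a Hausdorff space is a homeomorphism.

3. Such a group is a closed subgroup of a countable product of finite groups. Embed these finite groups in alternating groups of distinct degrees at least $5$, and apply Theorem A.

4. We use a construction of Willis [Wi]. Partition $\mathbb N$ into blocks of sizes $5,6,7,\dots$, and let $U=\prod_{n\ge5}\mathrm{Alt}(n)$ act blockwise. Let $A$ be the group of finitary even permutations of $\mathbb N$, and put $H=AU$.

   Each element of $A$ centralizes an open subgroup of $U$. So $H$ has a group topology in which $U$, with its product topology, is open. Since $A$ is countable, $H$ is a non-discrete locally compact Polish group. A homomorphism that is continuous on $U$ is continuous on $H$, so $H$ has the automatic continuity property.

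   The normal subgroup $A$ is simple and dense, and it has trivial centralizer. Every nontrivial normal subgroup of $H$ therefore contains $A$ and is dense. ∎

The cardinal bound in Theorems A and B is optimal, because $G$ with the discrete topology has density $\mathfrak c$. The next example shows that (a) does not imply (e) without a bound on the number of generators.

**Example.** For $n\ge6$, let $P_n$ be a finite direct power of $\mathrm{Alt}(n)$ that cannot be generated by $n$ elements. Let $\Omega_n$ be the disjoint union of the coset spaces $P_n/H$ over all proper subgroups $H$. Put
$$G_n=\mathrm{Alt}(5)^{\Omega_n}\rtimes P_n.$$

No point of $\Omega_n$ is fixed by all of $P_n$, so $P_n$ normally generates $G_n$. Since $P_n$ has no nontrivial homomorphism to $\mathrm{Alt}(5)$, neither does $G_n$. Every simple quotient of $G_n$ therefore kills the base group and is isomorphic to $\mathrm{Alt}(n)$. Thus $\rho(G_n)\to\infty$.

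The group $G=\prod G_n$ acts on $\Omega=\bigsqcup\Omega_n$ through $\prod P_n$. Any $j$ elements of $G$ have a common fixed point in $\Omega_n$ for every $n\ge j$. So some nonprincipal ultrafilter $\mathcal U$ on $\Omega$ contains the fixed point set of every element of $G$.

Write elements of $G$ as pairs $(b,s)$ with $b\in\mathrm{Alt}(5)^\Omega$ and $s\in\prod P_n$. Then $(b,s)\mapsto\lim_{\mathcal U}b$ is a homomorphism onto $\mathrm{Alt}(5)$ that is trivial on $F$. Its kernel is a non-open subgroup of index $60$.
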